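\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{mprop}[mthm]{Proposition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{mrem}[mthm]{Remark}
\newtheorem{const}[prop]{Construction}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}\newcommand{\Sph}{\mathbb{S}}
\newcommand{\lD}{\mathsf{D}}\newcommand{\hD}{\widehat{\mathsf{D}}}
\newcommand{\FM}{\mathsf{FM}}\newcommand{\bN}{\mathsf{N}}
\newcommand{\HGC}{\mathrm{HGC}}\newcommand{\Graphs}{\mathsf{Graphs}}
\newcommand{\Map}{\mathrm{Map}}\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Sur}{\mathrm{Sur}}\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sgn}{\mathrm{sgn}}\newcommand{\cre}{\mathrm{cr}\,}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fg}{\mathfrak{g}}
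\newcommand{\cL}{\mathcal{L}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\bA}{\mathbf{A}}\newcommand{\bE}{\mathbf{E}}\newcommand{\bH}{\mathbf{H}}
\newcommand{\bX}{\mathbf{X}}\newcommand{\bY}{\mathbf{Y}}\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\st}{\pi^{\mathrm{st}}}
\newcommand{\Embbar}{\overline{\mathrm{Emb}}_{\partial}}

\begin{document}
\title{The homotopy of mapping spaces of $E_n$ operads at an odd prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fresse, Turchin and Willwacher computed the rational homotopy of the spaces $\Map^h(\lD_m,\lD_n)$ of maps between little discs operads by means of the hairy graph complex. We show that this complex also controls torsion. For $n-m\geq 3$ and every odd prime $p$, the loop space of the $p$-completion of $\Map^h(\lD_m,\lD_n)$ agrees, through degree $(p-1)(n-m-2)$, with the infinite loop space of the Moore spectrum of the hairy graph complex. In this range the homotopy groups are therefore the hairy graph homology with coefficients in the stable homotopy groups of spheres. The factor $p-1$ in the range is optimal. The results apply to spaces of long embeddings, and they have a truncated form which holds in codimension two.
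\end{abstract}
\maketitle

\part*{Introduction}

Let $\lD_n$ be the operad of little $n$-discs, with one point in arity zero. The derived mapping spaces $\Map^h(\lD_m,\lD_n)$ owe much of their interest to the embedding calculus. When $n-m\geq 3$, they are $(m+1)$-fold deloopings of the spaces of long embeddings modulo immersions \cite{BW,DT}.

Fresse, Turchin and Willwacher \cite[Theorems 1, 2, 15]{FTW} identified $\Map^h(\lD_m,\lD_n^{\Q})$ with the nerve of the hairy graph complex $\HGC_{m,n}$. They also showed that, for $n-m\geq 3$, this nerve is the rationalization of the simply connected space $\Map^h(\lD_m,\lD_n)$. In particular,
\begin{equation}\label{eq:FTW}
\pi_i\Map^h(\lD_m,\lD_n)\otimes\Q\cong H_{i-1}(\HGC_{m,n}\otimes\Q).
\end{equation}
To our knowledge, the torsion has been studied only for $m=1$, notably by Boavida de Brito and Horel \cite{BH2}, and in a range governed by graphs with at most one loop, notably by Mu\~noz-Ech\'aniz \cite{ME}.

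Our aim is to replace the rationalization by the completion at a single odd prime, for all $m$ and all loop orders, in an explicit range of degrees which tends to infinity with the prime.

\subsection*{Main results}
We assume $m\geq 1$ throughout. The complex $\HGC_{m,n}$ is spanned by connected graphs with at least one hair, whose internal vertices are at least trivalent. Its differential splits vertices. This definition makes sense over $\Z[1/2]$, and we use it over this ring (Section~\ref{ss:graphs}). The \emph{weight} of a graph is its number of edges, hairs included, minus its number of internal vertices.

For a chain complex $C$, let $\Sph[C]$ be the wedge over all $j$ of the $j$-fold suspensions of the Moore spectra of the groups $H_j(C)$. We write $\tau_{\leq a}$ for Postnikov sections and $\st_s$ for the $s$th stable homotopy group of spheres.

\begin{mthm}\label{thm:main}
Let $n-m\geq 3$, let $p$ be an odd prime, and put $\nu=(p-1)(n-m-2)$. There is an equivalence of pointed spaces
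\[
\tau_{\leq\nu}\,\Omega\bigl(\Map^h(\lD_m,\lD_n)^{\wedge}_p\bigr)\simeq\tau_{\leq\nu}\,\Omega^{\infty}\Sph[\HGC_{m,n}\otimes\Z_p].
\]
\end{mthm}

We deduce this from a result about the operads truncated at arity $p-1$, which has a longer range and includes codimension two. Let $\HGC^{\leq w}_{m,n}$ be the summand spanned by the graphs of weight at most $w$.

\begin{mthm}\label{thm:trunc}
Let $n-m\geq 2$, with $p$ and $\nu$ as above. There is an equivalence of pointed spaces
\[
\tau_{\leq\nu+m}\,\Omega\bigl(\Map^h_{\leq p-1}(\lD_m,\lD_n)^{\wedge}_p\bigr)\simeq\tau_{\leq\nu+m}\,\Omega^{\infty}\Sph[\HGC^{\leq p-2}_{m,n}\otimes\Z_p].
\]
\end{mthm}

In any given degree, it is now enough to invert finitely many explicit primes.

\begin{mcor}\label{cor:groups}
Let $n-m\geq 3$ and $k\geq 2$. For $1\leq i\leq k(n-m-2)+1$, there is an isomorphism
\begin{equation}\label{eq:groups}
\pi_i\Map^h(\lD_m,\lD_n)\otimes\Z[1/k!]\cong\bigoplus_{s\geq 0}H_{i-1-s}(\HGC_{m,n}\otimes\st_s)\otimes\Z[1/k!].
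\end{equation}
\end{mcor}

Taking $k$ large and tensoring with $\Q$ gives back \eqref{eq:FTW}. The corollary shows two sources of torsion and says that there is no other one in its range. The first is the torsion of the graph homology. The second is that each free summand of the graph homology carries a copy of the stable stems. Some bound on $i$ is necessary, and ours is close to the best bound that is independent of $m$.

\begin{mprop}\label{prop:sharp}
Let $p$ be an odd prime and let $c\geq 4$ be even. Put $m=(p-1)c-2$, $n=m+c$ and $k=p-1$. In degree $i=(p-1)c-1$, the two sides of \eqref{eq:groups} have non-isomorphic $p$-primary parts.
\end{mprop}

This degree exceeds the bound of Corollary~\ref{cor:groups} by $2p-4$, whatever the codimension $c$.

\begin{mrem}
Our theorems describe the loop space of the mapping space. We do not prove a $p$-adic form of the description of its delooping by the Lie structure of $\HGC_{m,n}$, and we do not treat $p=2$ or $n-m\leq 1$. The equivalences depend on choices.
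\end{mrem}

\subsection*{The operadic and algebraic results}
The Hopf cooperad models of \cite{FTW} need a ground field of characteristic zero, so we follow another route. Let $\fp_{n,w}$ be the part of weight $w$ of the operad of graded Drinfeld--Kohno Lie algebras over $\Z_p$. The first step is a coformality statement for the loop space of the $p$-completion $\hD_n$ of $\lD_n$. Operads in spectra are taken with respect to the cartesian product.

\begin{mthm}\label{thm:loop}
Let $n\geq 3$, let $p$ be an odd prime, and put $\mu=(p-1)(n-2)$. In arities $\leq p-1$, the operad $\hD_n$ lifts to an operad in pointed spaces, and there is an equivalence of such operads
\[
\tau_{<\mu}\,\Omega\hD_n\simeq\prod_{w=1}^{p-2}\Omega^{\infty}\bA_w .
\]
Here $\bA_w$ is an operad in spectra. Each of its components is the section $\tau_{<\mu}$ of a finite wedge of $p$-complete spheres of dimension $w(n-2)$, and $\pi_{w(n-2)}\bA_w\cong\fp_{n,w}$ as operads.
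\end{mthm}

We split off the weights by using the action of the Grothendieck--Teichm\"uller group on $\hD_n$, constructed by Boavida de Brito and Horel \cite{BH1}. This use of the action comes from \cite{Pe,CH,BH1,BH2}. We combine it with a logarithm made from the power maps of the loop space, which lets us go past the first torsion in the homotopy groups of spheres.

The second step computes the maps from $\lD_m$ to an operad in spectra in terms of diagrams indexed by surjections. The last step resolves $\fp_{n,w}$ by graphs. Let $J_w(S)$ be the complex over $\Z_p$ of internally connected graphs of weight $w$ with external vertex set $S$.

\begin{mthm}\label{thm:graphs}
For $w<p$ there is an isomorphism $H(J_w(S))\cong\fp_{n,w}(S)$, compatible with the maps induced by injections and by surjections of finite sets.
\end{mthm}

In characteristic zero, Theorem~\ref{thm:graphs} is known from \cite{LT,SW,AT}, and the passage from diagrams indexed by surjections to hairy graphs is due to Arone and Turchin \cite{AT}.

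\subsection*{Applications to embedding spaces}
Let $\Embbar(D^m,D^n)$ be the homotopy fiber of the inclusion of embeddings into immersions of discs, standard near the boundary. For $n-m\geq 3$, it is equivalent to $\Omega^{m+1}\Map^h(\lD_m,\lD_n)$ by \cite[Theorem 1.3]{BW}. Corollary~\ref{cor:groups} therefore gives the following.

\begin{mcor}\label{cor:emb}
Let $n-m\geq 3$ and $k\geq 2$. For $0\leq i\leq k(n-m-2)-m$,
\[
\pi_i\Embbar(D^m,D^n)\otimes\Z[1/k!]\cong\bigoplus_{s\geq 0}H_{i+m-s}(\HGC_{m,n}\otimes\st_s)\otimes\Z[1/k!].
\]
\end{mcor}

\begin{mrem}
For $m=1$, Boavida de Brito and Horel \cite[Corollary C]{BH2} identify the $p$-local homotopy groups of the space of long knots with the second page of the Goodwillie--Weiss spectral sequence. Their range is $i<2p+2n-4$ if $n>4$, and $i<2p$ if $n=4$. Our range for $m=1$ is $i<(p-1)(n-3)$, which is longer exactly when $(p-3)(n-5)>8$.

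For general $m$, Mu\~noz-Ech\'aniz \cite{ME} describes the spaces of long embeddings away from $2$ in degrees up to $2n-m-6$, by pseudoisotopy theory. He finds a copy of the stable stems attached to the one-loop classes, at the primes not dividing the order of their dihedral symmetry groups. Corollary~\ref{cor:emb} extends this pattern to all loop orders, and beyond his range when $p$ is large. For small primes, his results and those of \cite{BH2} include cases which ours do not.
\end{mrem}

\subsection*{Organization of the paper}
After a preliminary part, we proceed in three steps.
\begin{itemize}
\item Part~\ref{part:loop} studies the target operad and proves Theorem~\ref{thm:loop}.
\item Part~\ref{part:maps} computes the spaces of maps from $\lD_m$ to an operad in spectra.
\item Part~\ref{part:graphs} proves Theorem~\ref{thm:graphs} and the main results.
\end{itemize}

\setcounter{part}{-1}
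\part{Background}

We fix an odd prime $p$, a positive integer $\lambda$ which generates $\F_p^{\times}$, and integers $m\geq 1$ and $n\geq m+2$. We put
\[
\mu=(p-1)(n-2),\qquad\nu=(p-1)(n-m-2),\qquad\delta=m(p-2)-1,
\]
so that $\mu-1-\delta=\nu+m$. Gradings are homological, and $C[a]_j=C_{j-a}$. Diagrams of spaces and spectra are homotopy coherent, except when we refer to a model structure.

\subsection{Conventions on spectra}
The homology of a spectrum is integral unless we say otherwise. The $p$-complete sphere is a Moore spectrum for $\Z_p$. We use two standard observations.

\begin{lemm}\label{lem:split}
Let $\phi$ be an endomorphism of a diagram $\bY$ of $p$-local spectra. Suppose that the homotopy groups of every value of $\bY$ are direct sums of subgroups on which $\phi$ acts by $\lambda^a$, for $1\leq a\leq p-1$. Then $\bY\simeq\bigvee_a\bY_a$, where the diagram $\bY_a$ realizes the $a$th summand.
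\end{lemm}

\begin{proof}
Let $\bY_a$ be the telescope of $\prod_{b\neq a}(\phi-\lambda^b)$. This endomorphism acts by a unit on the $a$th summand and by zero on the others. So $\bY\to\prod_a\bY_a$ is an equivalence.
\end{proof}

\begin{lemm}\label{lem:moore}
Let $C$ be a complex concentrated in at most $2p-3$ consecutive degrees. Let $\bY$ be a bounded below $p$-local spectrum with $H_j(\bY)\cong H_j(C)$ for $j\leq b$. Then $\tau_{<b}\bY\simeq\tau_{<b}\Sph[C]$.
\end{lemm}

\begin{proof}
The $p$-local stems vanish in degrees $0<s<2p-3$, so the Hurewicz map $\pi_j\bY\to H_j(\bY)$ is bijective for $j\leq b$. Any homomorphism $A\to\pi_j\bY$ is induced by a map from the $j$-fold suspended Moore spectrum of $A$. Hence the wedge of the summands of $\Sph[C]$ with $j\leq b$ maps both to $\bY$ and to $\Sph[C]$ with $b$-connected cofiber.
\end{proof}

\subsection{Truncated operads}
From now on, an \emph{operad} $P$ is truncated at arity $p-1$ and satisfies $P(0)=P(1)=*$. It consists of objects $P(S)$ for $2\leq|S|\leq p-1$, with relabelings, partial compositions $x\circ_s y$, and restrictions $x\mapsto x|_U$ for $U\subset S$, which record composition with the point of arity zero.

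Topological operads carry the Reedy model structure of \cite[Section II.8.4]{Fr} and \cite[Section 10.1]{FTW}. Its weak equivalences are aritywise, and its fibrations are defined by the matching objects $MP(S)=\lim_{U\subsetneq S}P(U)$. Its cofibrations are detected on the underlying non-unitary operads, where restrictions are forgotten. Its derived mapping spaces agree with those of the category of all truncated operads \cite{FTW2}.

Operads are the algebras of a multi-sorted algebraic theory $\mathbb T$. By \cite{Be} and \cite[Section 5.5.9]{Lu}, their homotopy theory is that of product-preserving functors from $\mathbb T$ to spaces. We define operads in any $\infty$-category with finite products in the same way. Product-preserving functors, such as $p$-completion, $\Omega$, $\Omega^\infty$ and $\tau_{<a}$, then act on operads.

\subsection{The arity tower}\label{ss:tower}
We model $\lD_m$ by the Fulton--MacPherson operad $\FM_m$. The space $\FM_m(r)$ is a compact orientable manifold with corners of dimension $m(r-1)-1$, with a free $\Sigma_r$-action. Its interior is the space of configurations of $r$ points in $\R^m$ modulo translations and dilations. The underlying non-unitary operad is built by freely attaching the pairs $(\FM_m(r),\partial\FM_m(r))$, so $\FM_m$ is cofibrant. In the same way, $\FM_\infty=\bigcup_m\FM_m$ is a cofibrant model of the terminal operad.

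Let $Q$ be an operad with simply connected components, and let $\bN Q(r)$ be the fiber of the matching map $Q(r)\to MQ(r)$ of a fibrant model. We recall the following facts from \cite[Section 10.2]{FTW}; see also \cite{GW} for general operads.
\begin{itemize}
\item The group $\pi_j\bN Q(r)$ is the intersection of the kernels of the restrictions $\pi_jQ(r)\to\pi_jQ(r-1)$.
\item The space $\bN\lD_n(r)$ is $(n-2)(r-1)$-connected.
\item Each fiber of $\Map^h_{\leq r}(\FM_m,Q)\to\Map^h_{\leq r-1}(\FM_m,Q)$ is a space of sections, prescribed on the boundary, of a fibration over $\FM_m(r)/\Sigma_r$ with fiber $\bN Q(r)$.
\end{itemize}
The last fact uses only the above presentation of $\FM_m$, and it also holds for $m=\infty$.

\begin{lemm}\label{lem:tower}
\begin{enumerate}
\item If the components of $Q$ are $a$-connected, with $a>\delta$, then $\Map^h_{\leq p-1}(\lD_m,Q)$ is $(a-\delta)$-connected.
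\item The space $\Map^h_{\leq p-1}(\lD_m,\lD_n)$ is simply connected, with finitely generated homotopy groups. Its $p$-completion is $\Map^h_{\leq p-1}(\lD_m,\hD_n)$.
\item If $n-m\geq 3$, the map from the untruncated space $\Map^h(\lD_m,\lD_n)$ to $\Map^h_{\leq p-1}(\lD_m,\lD_n)$ is bijective on $\pi_i$ for $i\leq\nu+1$.
\end{enumerate}
\end{lemm}

\begin{proof}
A space of relative sections with $a$-connected fibers, over a complex of dimension $d\leq a$, is $(a-d)$-connected. This gives (1). For $Q=\lD_n$, it shows that the fibers at stage $r$ are $((n-m-2)(r-1)+1)$-connected, which gives (3). By induction over the finitely many cells of $\FM_m(r)/\Sigma_r$, the homotopy groups of these simply connected fibers are finitely generated, and replacing $\lD_n$ by $\hD_n$ tensors them with $\Z_p$. The five lemma gives (2).
\end{proof}

\subsection{The Drinfeld--Kohno Lie algebras}
Let $A$ be an operad in abelian groups, for the direct sum. Composition with zero elements gives maps $u_*:A(S)\to A(S')$ for injections $u:S\to S'$, and $f^*:A(S)\to A(S')$ for surjections $f:S'\to S$. The \emph{cross effect}
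\[
\cre A(S)=A(S)\Big/\sum_{U\subsetneq S}A(U)
\]
is a contravariant functor with respect to surjections \cite{Pi1}.

Let $\fp_n(S)$ be the graded Lie algebra over $\Z_p$ with generators $t_{ij}=(-1)^nt_{ji}$, for $i\neq j$ in $S$, of degree $n-2$ and weight $1$. The relations are $[t_{ij},t_{kl}]=0$ and $[t_{ij},t_{ik}+t_{jk}]=0$, for distinct indices. These Lie algebras form an operad, with
\[
u_*t_{ij}=t_{u(i)u(j)},\qquad f^*t_{ij}=\sum_{f(a)=i,\ f(b)=j}t_{ab}.
\]
A restriction kills the generators having a forgotten index. The part $\fp_{n,w}$ of weight $w$ lies in degree $w(n-2)$.

\subsection{Graph complexes}\label{ss:graphs}
We use Kontsevich's operad $\Graphs_n$, reviewed in \cite[Section 7]{FTW}, over $\Z[1/2]$. The module $\Graphs_n(S)$ is spanned by graphs with external vertex set $S$ and unlabeled internal vertices of valence at least three, such that every component meets $S$. Loops and multiple edges are allowed. Edges have degree $n-1$, internal vertices have degree $-n$, and reversing an edge gives the sign $(-1)^n$. A graph with an odd automorphism is zero, and the other graphs form a basis.

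The differential has two kinds of terms, each with coefficient $\pm1$.
\begin{itemize}
\item Divide the half-edges at an internal vertex into two unordered parts of size at least two, and separate the parts by a new edge.
\item Choose at least two half-edges at an external vertex $i$, and move them to a new internal vertex joined to $i$ by a new edge.
\end{itemize}
It preserves the weight. The \emph{internal components} of a graph are the pieces which remain when the external vertices are removed from its geometric realization. The \emph{loop order} of an internally connected graph is the first Betti number of this one piece.

Let $C_w(h)\subset\Graphs_n(h)$ be spanned by the internally connected graphs of weight $w$ whose $h$ external vertices are univalent. Then
\[
\HGC_{m,n}=\bigoplus_{w,h\geq 1}\HGC^{w,h}_{m,n},\qquad\HGC_{m,n}^{w,h}=(C_w(h)\otimes\sgn^{\otimes m})_{\Sigma_h}[m-mh].
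\]
A graph of $\HGC^{w,h}_{m,n}$ with $v$ internal vertices has loop order $g=w-h+1\geq 0$ and degree $(n-1)w-v-m(h-1)$. Counting half-edges gives $2(w+v)\geq 3v+h$. Hence
\begin{equation}\label{eq:bounds}
h\leq w+1,\qquad 0\leq v\leq 2w-h,\qquad\text{degree}\geq(n-m-2)w+(m-1)g+1.
\end{equation}

\part{The loop space of the little discs operad at a prime}\label{part:loop}

The operad $\lD_n$ has no base point, because the symmetric groups act freely on finite complexes. We show that a base point exists after completion, in arities less than $p$. We then form the loop operad and decompose it.

\section{Base points and the Grothendieck--Teichm\"uller action}

\begin{lemm}\label{lem:base}
The space $\Map^h_{\leq p-1}(\FM_\infty,\hD_n)$ is non-empty and connected.
\end{lemm}

\begin{proof}
Let $2\leq r<p$. The cohomology of $\FM_l(r)$ lies in the degrees $a(l-1)$ with $0\leq a\leq r-1$. By Poincar\'e duality, $H_j(\FM_l(r),\partial)$ vanishes unless $j=r-2$ or $j\geq r-2+(l-1)$. So $H_*(\FM_\infty(r),\partial)$ is concentrated in degree $r-2$.

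The space $\FM_\infty(r)$ is contractible and $r!$ is prime to $p$. The transfer therefore shows that
\[
H^j(\FM_\infty(r)/\Sigma_r,\partial;A)=0\qquad(j\geq r)
\]
for every local system $A$ of $\Z_{(p)}$-modules. The groups $\pi_j\bN\hD_n(r)$ are $\Z_{(p)}$-modules, and they vanish for $j<r$ because $n\geq 3$. The obstructions to the existence and to the uniqueness of the sections of Section~\ref{ss:tower} lie in $H^{j+1}$ and $H^j$ with coefficients in $\pi_j\bN\hD_n(r)$. All these groups vanish, so every fiber in the arity tower is non-empty and connected.
\end{proof}

We choose a point of this space and regard $\hD_n$ as an operad in pointed spaces. Let $t_{ij}\in\pi_{n-2}\Omega\hD_n(S)$ be the class obtained by moving the point $j$ around the point $i$. These classes form a basis, and they satisfy the Drinfeld--Kohno relations for the Samelson bracket \cite{FH,CG}. We obtain a map
\begin{equation}\label{eq:DK}
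\fp_n\to\pi_*\Omega\hD_n.
\end{equation}
It is a morphism of operads. Indeed, the structure maps on both sides preserve brackets, and they agree in degree $n-2$, where both sides are $H_{n-1}(\lD_n;\Z_p)$.

\begin{lemm}\label{lem:galois}
The pointed operad $\hD_n$ has an endomorphism $\phi$ which acts by $\lambda^w$ on the image of $\fp_{n,w}$ under \eqref{eq:DK}, for every $w$.
\end{lemm}

\begin{proof}
By \cite[Theorem E]{BH1}, in the form recalled in \cite{BH2}, the pro-$p$ Grothendieck--Teichm\"uller group acts on the $p$-completed little $n$-discs $\infty$-operad. Its action on the completed sphere in arity two has degree given by the cyclotomic character, which is onto $\Z_p^\times$. By \cite{CM,FTW2}, we thus get an endomorphism $\phi$ of $\hD_n$ of degree $\lambda$ in arity two. By Lemma~\ref{lem:base}, it can be made pointed.

The restrictions identify $\pi_{n-1}\hD_n(S)$ with the product of the groups $\pi_{n-1}\hD_n(\{i,j\})$. So $\phi$ multiplies each $t_{ij}$ by $\lambda$, and each bracket of length $w$ by $\lambda^w$.
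\end{proof}

\section{The logarithm and the proof of Theorem~\ref{thm:loop}}

Let $X$ be a finite product of components of $\hD_n$. Let $\fg=\bigoplus_w\fg_w$ be the direct sum of the corresponding Drinfeld--Kohno Lie algebras. We need three classical facts.

First, $H_*(\Omega X;\F_p)$ is the enveloping algebra $U$ of $\fg/p$, as a Hopf algebra \cite{CG,FH}. For $w<p$, the module $\fg_w$ is free and $\fg_w/p$ injects into the part $U_w$ of weight $w$.

Second, the loop space of a configuration space is the product over $j$ of the spaces $\Omega\bigvee_{i<j}S^{n-1}$, by means of the classes $t_{ij}$ \cite{FH}. We apply the Hilton--Milnor theorem to these factors, and then Serre's splitting $\Omega S^{d+1}\simeq S^d\times\Omega S^{2d+1}$, which holds at odd primes for odd $d$; see \cite{Ne}. This gives
\begin{equation}\label{eq:hilton}
\Omega X\simeq\prod_{x\in\mathcal B}(Y_{|x|})^{\wedge}_p,\qquad Y_d=\begin{cases}S^d,&d\text{ odd},\\ \Omega S^{d+1},&d\text{ even}.\end{cases}
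\end{equation}
Here $\mathcal B\subset\fg$ consists of the basic products $b$ of each factor and of the squares $[b,b]$ of those of odd degree. The bottom sphere of the factor $x$ represents $x$. For $w<p$, the elements of $\mathcal B$ of weight $w$ form a basis of $\fg_w$.

Third, if $d$ is odd, the stabilization map
\begin{equation}\label{eq:serre}
\pi_{d+s}(S^d)\to\st_s\quad\text{is a $p$-local isomorphism for $s<(d+1)(p-1)-2$}
\end{equation}
by Serre's double suspension theorem \cite{To,Ne}.

The next construction is a topological form of the first Eulerian idempotent. Splitting suspensions by the eigenvalues of power maps is a classical device. What matters here is its functoriality.

\begin{const}
For any pointed space $X$, let $\Psi$ be the endomorphism of $\Sigma^\infty\Omega X$ induced by a fixed self-map of degree $\lambda$ of the circle. Let $\bE'(X)$ be the telescope of
\[
e=\prod_{q=2}^{p-1}(\Psi-\lambda^q),
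\]
and put $\bE(X)=\tau_{<\mu}(\bE'(X)^{\wedge}_p)$. This is a functor from pointed spaces to connective spectra, with a natural map $\log:\Omega X\to\Omega^\infty\bE(X)$.
\end{const}

\begin{lemm}\label{lem:log}
Let $X$ be a finite product of components of $\hD_n$.
\begin{enumerate}
\item The elements of $\mathcal B$ induce an equivalence $\tau_{<\mu}\bigvee_{x}\Sigma^{|x|}\Sph^{\wedge}_p\to\bE(X)$.
\item The map $\log$ is bijective on $\pi_j$ for $j<\mu$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $F_q\subset U_w$ be spanned by the products of at most $q$ elements of $\fg/p$. Thus $F_1=\fg_w/p$ and $F_w=U_w$ for $1\leq w<p$. On $U$, the map $\Psi$ is the $\lambda$-fold coproduct followed by the product. It sends a product of $q$ primitive elements to a sum of $\lambda^q$ reorderings of this product. So it acts by $\lambda^q$ on $F_q/F_{q-1}$. Therefore $e$ maps $U_w$ into $\fg_w/p$, and acts by a unit on this subspace.

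It follows that the map to $\bE'(X)$ from the wedge of the spheres $x\in\mathcal B$ of weight $<p$ is bijective on $\F_p$-homology in degrees $<p(n-2)$. After completion, it is bijective on $\pi_j$ for $j\leq p(n-2)-2$. Since $\mu-1\leq p(n-2)-2$, this proves (1).

For (2), fix $j<\mu$ and consider the maps
\[
\bigoplus_x\pi_j(S^{|x|})\otimes\Z_p\to\pi_j\Omega X\xrightarrow{\log}\pi_j\bE(X)=\bigoplus_x\st_{j-|x|}\otimes\Z_p.
\]
The composite is the stabilization. Let $d=|x|\geq n-2$ and $s=j-d$, so that $s\leq d(p-1)-1-d$. If $d$ is odd, then \eqref{eq:serre} applies to $S^d$. If $d$ is even, it applies to both $S^{d-1}$ and $S^{d+1}$. In either case, $p$-locally, the stabilization $\pi_jS^d\to\st_s$ is onto and factors through an isomorphism $\pi_jY_d\cong\st_s$. By \eqref{eq:hilton}, the first map and the composite are surjections with the same kernel. So $\log$ is bijective.
\end{proof}

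\begin{proof}[Proof of Theorem~\ref{thm:loop}]
Compose the functor $\hD_n$ on $\mathbb T$ with $\bE$, to get a diagram $\bA$ of connective spectra. Lemma~\ref{lem:log}(2) gives $\Omega^\infty\bA\simeq\tau_{<\mu}\Omega\hD_n$. In particular $\bA$ preserves products, so it is an operad in spectra.

By Lemma~\ref{lem:log}(1), the map \eqref{eq:DK} and the action of the stable stems give natural isomorphisms
\[
\bigoplus_{w=1}^{p-2}\fp_{n,w}\otimes\st_{j-w(n-2)}\cong\pi_j\bA\qquad(j<\mu).
\]
The endomorphism $\phi$ of Lemma~\ref{lem:galois} acts on $\bA$. It commutes with the action of the stable stems, so it acts by $\lambda^w$ on the whole $w$th summand. Lemma~\ref{lem:split} gives $\bA\simeq\bigvee_w\bA_w$, and the retracts $\bA_w$ are again operads. The spheres of weight $w$ in Lemma~\ref{lem:log}(1) identify the components of $\bA_w$.
\end{proof}

\part{Mapping spaces with values in operads in spectra}\label{part:maps}

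We introduce a class of operads into which the maps from $\FM_m$ can be written down. We then show that every operad in connective spectra belongs to this class.

\section{Operads associated to modules over surjections}

A \emph{module} is a contravariant functor on the category of sets $S$ with $2\leq|S|\leq p-1$ and surjections. We give topological modules the projective model structure. The following construction is a non-additive form of the inverse of Pirashvili's cross effect \cite{Pi1}. For a module concentrated on two-element sets, it gives Sinha's choose-two operads \cite{Si}.

\begin{const}
For a module $Z$, put
\[
\cR Z(S)=\prod_{U\subset S,\ |U|\geq 2}Z(U).
\]
The restrictions are the projections. Let $x\in\cR Z(S)$ and $y\in\cR Z(T)$, and let $\pi:(S\setminus\{s\})\sqcup T\to S$ collapse $T$ to $s$. We set
\[
(x\circ_sy)_U=\begin{cases}y_U,&\text{if }U\subset T,\\ (\pi|_U)^*x_{\pi(U)},&\text{otherwise}.\end{cases}
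\]
For a composite along a tree, the coordinate $U$ is read at the vertex where the paths from the leaves in $U$ to the root first all meet. The operad axioms follow from this description. The formulas use only products and structure maps, so they define $\cR$ in every $\infty$-category with finite products, compatibly with product-preserving functors. In abelian groups, they give
\begin{equation}\label{eq:cr}
\cre\cR Z=Z.
\end{equation}
\end{const}

Let $\Theta_m(S)$ be the space of non-constant maps $S\to\R^m$, modulo translations and dilations. It is a sphere of dimension $m(|S|-1)-1$, and precomposition makes $\Theta_m$ a module.

\begin{lemm}\label{lem:adj}
The functor $\cR$ is right Quillen. Its left adjoint $\cL$ factors through a colimit-preserving functor on non-unitary operads, which takes the free operad on a collection to the free module on that collection. Moreover, $\cL\FM_m\cong\Theta_m$ for $1\leq m\leq\infty$.
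\end{lemm}

\begin{proof}
A morphism $P\to\cR Z$ commutes with restrictions. So it has the form $x\mapsto(g(x|_U))_U$, for equivariant maps $g:P(S)\to Z(S)$. If it preserves compositions, then the top coordinate gives
\begin{equation}\label{eq:g}
g(x\circ_sy)=\pi^*g(x)\qquad(x,y\text{ of arity}\geq 2).
\end{equation}
Conversely, \eqref{eq:g} implies the condition on every coordinate $U$. Indeed, $(x\circ_sy)|_U$ is $y|_U$ if $U\subset T$, it is a relabeling of $x|_{\pi(U)}$ if $|U\cap T|\leq 1$, and it is $x|_{\pi(U)}\circ_sy|_{U\cap T}$ otherwise.

So $\cL P$ is the module generated by the spaces $P(S)$, subject to \eqref{eq:g}. This relation also says that $g$ is a morphism of non-unitary operads to $Z$, equipped with the composition $x\circ_sy=\pi^*x$. This proves the second assertion. The matching map of $\cR Z$ at $S$ is the projection with fiber $Z(S)$. Hence $\cR$ preserves fibrations and acyclic fibrations.

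The maps $\FM_m(S)\to\Theta_m(S)$, which send each infinitesimal cluster to its position, satisfy \eqref{eq:g}. As a non-unitary operad in sets, $\FM_m$ is free on the interiors of its components. So a point of $\cL\FM_m(S)$ is a partition of $S$ into at least two blocks, together with a configuration of the blocks modulo translations and dilations. Thus $\cL\FM_m(S)\to\Theta_m(S)$ is bijective. For finite $m$, it is a homeomorphism, since its source is compact and its target is Hausdorff. The case $m=\infty$ follows by passing to the colimit.
\end{proof}

In particular $\Theta_m$ is cofibrant, and
\begin{equation}\label{eq:adj}
\Map^h_{\leq p-1}(\lD_m,\cR Z)\simeq\Map^h(\Theta_m,Z).
\end{equation}
Since the spaces $\Theta_\infty(S)$ are contractible, the derived functor of $\cL$ preserves the terminal object.

\section{The structure of operads in spectra}

The result of this section is closely related to Hoang's description of the tangent category at the commutative operad \cite{Ho}. We give a direct proof of the truncated statement that we need.

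\begin{lemm}\label{lem:unit}
Let $Q$ be a pointed operad with $(d-1)$-connected components, where $d\geq 2$. The derived unit $Q\to\cR\cL Q$ is $(2d-2)$-connected in each arity.
\end{lemm}

\begin{proof}
Take $Q$ fibrant and represent the base point by a morphism $P_1=\FM_\infty\to Q$. We factor this morphism one arity at a time, as in \cite[Section II.8.4]{Fr}. Suppose that $P_{r-1}\to Q$ is a Reedy acyclic fibration in arities $<r$. Put $K_0=P_{r-1}(r)$, and factor
\[
K_0\to K\to Q(r)\times_{MQ(r)}MP_{r-1}(r)
\]
as a relative free $\Sigma_r$-cell complex followed by an acyclic fibration. Let $P_r$ be obtained by freely attaching the pair $(K,K_0)$ to $P_{r-1}$, with restrictions given by $K\to MP_{r-1}(r)$. Then $P_r(r)=K\simeq Q(r)$, and $P_{p-1}$ is a cofibrant model of $Q$.

Assume inductively that the components of $P_{r-1}$ and $\cL P_{r-1}$ are $(d-1)$-connected. Then the pair $(K,K_0)$ is $(d-1)$-connected. We use the usual filtration of a free attachment \cite[Section 5]{BM}. Its pieces in $P_r(S)$ are indexed by the trees with leaves $S$, without unary vertices, which have $t\geq 1$ marked vertices of arity $r$ and no two adjacent unmarked vertices. The piece of such a tree is the product of the pair $(K,K_0)^t$ with the components of $P_{r-1}$ at the unmarked vertices.

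It follows that $P_r(S)$ is $(d-1)$-connected, and that the pieces with $t\geq 2$ have no relative homology below degree $2d$. A tree with $t=1$ is determined by the set $U\subset S$ of leaves above the marked vertex, and by a partition $\rho$ of $U$ into $r$ blocks. The K\"unneth theorem gives
\begin{equation}\label{eq:rel}
H_j(P_r(S),P_{r-1}(S))\cong\bigoplus_{(U,\rho)}H_j(K,K_0)\qquad(j\leq 2d-2).
\end{equation}

By Lemma~\ref{lem:adj}, the space $\cL P_r(U)$ is obtained from $\cL P_{r-1}(U)$ by attaching one copy of $(K,K_0)$ for each partition $\rho$ of $U$ into $r$ blocks. So it is $(d-1)$-connected. By the K\"unneth theorem again, $H_j(\cR\cL P_r(S),\cR\cL P_{r-1}(S))$ is also the right hand side of \eqref{eq:rel} for $j\leq 2d-2$.

The coordinate $U'$ of the unit is $x\mapsto g(x|_{U'})$. Consider it on the piece $(U,\rho)$. If $U'\not\subset U$, it depends only on the unmarked root vertex, so it takes values in $\cL P_{r-1}(U')$. If $U'=U$, it is the projection to the copy of $K$ indexed by $\rho$, by \eqref{eq:g}. The unit thus acts on \eqref{eq:rel} by a matrix which is triangular for the inclusion of subsets, with identity diagonal blocks. So it is bijective on relative homology in degrees $\leq 2d-2$.

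The unit of $P_1$ is a map between contractible spaces. By induction on $r$, the mapping cone of $P_r(S)\to\cR\cL P_r(S)$ has no reduced homology in degrees $\leq 2d-2$. Both spaces are simply connected, so the lemma follows.
\end{proof}

\begin{prop}\label{prop:linear}
Every operad $\bA$ in connective spectra is equivalent to $\cR\bZ$ for a module $\bZ$ in spectra.
\end{prop}

\begin{proof}
Put $Q_j=\Omega^\infty\Sigma^j\bA$. The derived functor $\cL$ preserves the terminal object. So the modules $Z_j=\cL Q_j$ are pointed, and the canonical maps $\cL\Omega Q_{j+1}\to\Omega\cL Q_{j+1}$ make them a module in prespectra. Let $\bZ$ be the associated module in spectra.

The units $Q_j\to\cR Z_j$ form a map of prespectra. Since $\cR$ commutes with loops and with sequential colimits, we get a morphism $\bA\to\cR\bZ$. On $\pi_i$, it is the colimit of the maps $\pi_{i+j}Q_j\to\pi_{i+j}\cR Z_j$. These are bijective for large $j$, by Lemma~\ref{lem:unit}.
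\end{proof}

\section{The Hodge decomposition}

We now allow modules to take a value on one-point sets, and we extend the previous modules in spectra by zero. This extension is a left Kan extension, so it does not change the mapping spectra, which we denote by $\hom$. A \emph{cell} of dimension $d$ is the $d$-fold suspension spectrum of a representable module. The next statement is a form of Pirashvili's Hodge decomposition \cite{Pi2} over the $p$-local sphere.

\begin{prop}\label{prop:hodge}
There are modules in spectra $\bX_1,\dots,\bX_{p-1}$ with the following properties.
\begin{enumerate}
\item Each $\bX_h$ is a retract of the $p$-localization of a finite cell module of dimension at most $\delta$.
\item The module $\bX_h$ vanishes on sets of size $\neq h$. The homology of $\bX_h(h)$ is the $\Sigma_h$-module $\sgn^{\otimes m}\otimes\Z_{(p)}$, in degree $m(h-1)-1$.
\item For every $p$-local module $\bZ$ which vanishes on one-point sets,
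\[
\Map^h_{\leq p-1}(\lD_m,\Omega^\infty\cR\bZ)\simeq\prod_{h=1}^{p-1}\Omega^\infty\hom(\bX_h,\bZ).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $W(S)=(S^m)^{\wedge S}$, where surjections act by diagonal maps, and put $\bX=\Sigma^{-m-1}\Sigma^\infty W$. The sphere $W(h)$ is obtained from its fat diagonal by attaching finitely many free $\Sigma_h$-cells of dimension at most $mh$. So $\bX$ is a finite cell module of dimension at most $m(p-1)-m-1=\delta$.

A self-map of $S^m$ of degree $\lambda$ induces an endomorphism of $W$, of degree $\lambda^h$ on $W(h)$. Lemma~\ref{lem:split} gives $\bX_{(p)}\simeq\bigvee_h\bX_h$, and the summands satisfy (1) and (2).

Let $V(S)$ be the space of non-constant maps $S\to\R^m$. The morphism of modules $V\to\Theta_m$ is objectwise a principal bundle under the group of translations and dilations, which is homeomorphic to $\R^{m+1}$. It has a section, because $\Theta_m$ is cofibrant. Hence $V\cong\Theta_m\times\R^{m+1}$ as modules. Taking one-point compactifications gives a cofiber sequence
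\[
S^m\to W\to S^{m+1}\wedge(\Theta_m)_+ ,
\]
whose first term is a constant module. This term is freely generated on the one-point set, where $\bZ$ vanishes. So $\hom(\Sigma^\infty_+\Theta_m,\bZ)\simeq\hom(\bX,\bZ)$, and (3) follows from \eqref{eq:adj}.
\end{proof}

\part{The applications of graph complexes}\label{part:graphs}

It remains to compute the homology of the spectra $\hom(\bX_h,\bZ)$ for the modules which come from Theorem~\ref{thm:loop}. We work over $\Z_p$.

\section{Internally connected graphs and the proof of Theorem~\ref{thm:graphs}}

Let $J(S)=\bigoplus_wJ_w(S)$ be the subcomplex of $\Graphs_n(S)[-1]\otimes\Z_p$ spanned by the internally connected graphs. An injection acts by adding isolated external vertices. A surjection $f:S'\to S$ acts by the sum over all ways of moving each half-edge at $i\in S$ to a vertex in $f^{-1}(i)$.

As in \cite{SW}, the internally connected part of the differential of a union of graphs defines an $L_\infty$~structure on $J(S)$. Its binary bracket is the following sum: choose an external vertex $i$ and a non-empty set of half-edges at $i$ in each of the two graphs, and move these half-edges to a new internal vertex joined to $i$. The differential and this bracket commute with the maps induced by injections and surjections.

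The graphs with a single edge $ij$ are cycles, and they satisfy the Drinfeld--Kohno relations. In the three-index relation, the two terms are the tripod with opposite signs. We get a morphism of graded Lie algebras
\[
\kappa_S:\fp_n(S)\to H(J(S)),
\]
compatible with injections and surjections. We show that it is bijective in weights $<p$ by adapting the induction of \cite{LV,SW}, keeping track of denominators.

Write $J(S\sqcup\{0\})=J(S)\oplus J'$, where $J'$ is spanned by the graphs in which $0$ is not isolated. The graphs of $J'$ which have positive loop order, or in which $0$ has valence at least two, span a subcomplex. It is an ideal for the bracket. The quotient $\cT$ is the complex of trees rooted at $0$, with leaves labeled by elements of $S$. It is the free $L_\infty$~algebra on the edges $t_{i0}$.

\begin{lemm}\label{lem:trees}
The projection $J'\to\cT$ is a quasi-isomorphism in weights $w<p$.
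\end{lemm}

\begin{proof}
We attach an integer $q$ to each graph $\Gamma$ of $J'$. Put $q=0$ for the edges $t_{i0}$, and $q=1$ if $0$ has valence at least two. In the remaining case, the only edge $e$ at $0$ ends at an internal vertex. Contract $e$ onto $0$, and let $q$ be the number of internal components of $\Gamma/e$. All these components meet $0$.

The differential does not increase $q$. Indeed, if $0$ has valence at least two, the only term of $d\Gamma$ in which $0$ is univalent moves all the half-edges at $0$ to a new vertex, and this term has $q=1$. If $0$ is univalent, the terms of $d\Gamma$ correspond to terms of $d(\Gamma/e)$, and these can merge internal components but cannot disconnect them. So $q$ defines a filtration of $J'$ and of $\cT$, which is finite in each weight. We compare the associated graded complexes.

For $q=0$, they are equal. For $q=1$, the part of $\cT$ is zero. The part of $J'$ consists of the graphs in which $0$ has valence at least two, and of the subcomplex of those in which $0$ is univalent. The term of the differential described above maps the first module isomorphically to the second, with inverse $\Gamma\mapsto\pm\Gamma/e$. So this part is acyclic.

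For $q\geq 2$, the contraction of $e$ identifies the map of graded pieces with
\[
\Sym^q(J'[1])[-2]\to\Sym^q(\cT[1])[-2].
\]
In weight $w$, only factors of weight $<w$ occur, and $q\leq w<p$. The complexes are free over $\Z_p$, and $\Sigma_q$-coinvariants are exact. So this map is a quasi-isomorphism, by induction on $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
The complex of rooted trees with $w$ numbered leaves resolves the component of arity $w$ of the Lie operad over $\Z$ \cite{Fr2}. Since $\Sigma_w$-coinvariants are exact for $w<p$, the homology of $\cT$ in these weights is the free graded Lie algebra $\mathbb L$ on the $t_{i0}$. By Lemma~\ref{lem:trees}, the Lie morphism $\mathbb L\to H(J')$ is bijective in these weights.

Now consider the maps
\[
\fp_n(S)\oplus\mathbb L\to\fp_n(S\sqcup\{0\})\xrightarrow{\kappa}H(J(S))\oplus H(J').
\]
The first is onto, since the relations show that the subalgebra generated by the $t_{i0}$ is an ideal. The composite is bijective in weights $<p$, by induction on $|S|$, starting from the empty set. Hence $\kappa$ is bijective in these weights.
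\end{proof}

\section{From modules to hairy graphs, and the proof of Theorems~\ref{thm:main} and~\ref{thm:trunc}}

Let $\RHom$ denote derived morphisms in the category of modules with values in complexes over $\Z_{(p)}$. We regard $\cre\fp_{n,w}$ as concentrated in degree $w(n-2)$. The following argument is that of \cite[Section 2]{AT}, which Theorem~\ref{thm:graphs} makes available over $\Z_p$.

\begin{lemm}\label{lem:ext}
For $1\leq w\leq p-2$ and $1\leq h\leq p-1$,
\[
\RHom(H_*\bX_h,\cre\fp_{n,w})\simeq\HGC^{w,h}_{m,n}\otimes\Z_p.
\]
\end{lemm}

\begin{proof}
Let $I_w(S)$ be the quotient of $J_w(S)$ by the graphs with an isolated external vertex. The differential preserves the set of non-isolated external vertices, so $J_w(S)=\bigoplus_{U\subset S}I_w(U)$ as a complex. Theorem~\ref{thm:graphs} then shows that the module $I_w$ has homology $\cre\fp_{n,w}$. This lies in a single degree, so $I_w$ and $\cre\fp_{n,w}$ are quasi-isomorphic.

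Filter $I_w$ by the number $l$ of half-edges at external vertices. By \eqref{eq:bounds}, we have $1\leq l\leq w+1\leq p-1$. The splitting of an external vertex lowers $l$. So the graded pieces are the modules
\[
S\mapsto\bigl(C_w(l)[-1]\otimes\Z_p^{\Sur(l,S)}\bigr)_{\Sigma_l},
\]
where $\Sur(l,S)$ is the set of surjections. Since $l<p$, coinvariants agree with invariants and are exact.

The functor $B\mapsto B^{\Sur(l,-)}$ is an exact right adjoint to the evaluation at $l$, which is also exact. Therefore the derived morphisms from $H_*\bX_h$ to the $l$th graded piece form the complex
\[
\mathrm{Hom}_{\Sigma_l}\bigl(H_*\bX_h(l),C_w(l)[-1]\otimes\Z_p\bigr).
\]
By Proposition~\ref{prop:hodge}(2), this is zero for $l\neq h$, and it is $\HGC^{w,h}_{m,n}\otimes\Z_p$ for $l=h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trunc}]
By Lemma~\ref{lem:tower}(2), the completed mapping space is $\Map^h_{\leq p-1}(\lD_m,\hD_n)$, and it is connected. We base it at the morphism which factors through the base point of $\hD_n$. Its loop space is then $\Map^h_{\leq p-1}(\lD_m,\Omega\hD_n)$.

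By Proposition~\ref{prop:linear}, the operads of Theorem~\ref{thm:loop} have the form $\bA_w\simeq\cR\bZ_w$. The spectrum $\bZ_w(S)$ is a retract of $\bA_w(S)$, so it is $p$-local. Put $\bH_{w,h}=\hom(\bX_h,\bZ_w)$. Theorem~\ref{thm:loop} and Proposition~\ref{prop:hodge}(3) give a map
\begin{equation}\label{eq:compare}
\Map^h_{\leq p-1}(\lD_m,\Omega\hD_n)\to\prod_{w=1}^{p-2}\prod_{h=1}^{p-1}\Omega^\infty\bH_{w,h}.
\end{equation}
Its fiber is the space of maps to an operad with $(\mu-1)$-connected components. This fiber is $(\nu+m)$-connected by Lemma~\ref{lem:tower}(1). So \eqref{eq:compare} is bijective on $\pi_j$ for $1\leq j\leq\nu+m$.

We now compute the homology of $\bH_{w,h}$. The map from a spectrum to its section $\tau_{<\mu}$ is bijective on homology in degrees $<\mu$, and onto in degree $\mu$. So, in degrees $\leq\mu$, the homology of $\bA_w$ is $\fp_{n,w}$. By \eqref{eq:cr}, that of $\bZ_w$ is $\cre\fp_{n,w}$. The lowest Postnikov section
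\[
H\Z\wedge\bZ_w\to\cre\fp_{n,w}
\]
therefore has a $\mu$-connected fiber.

By Proposition~\ref{prop:hodge}(1), the functor $\hom(\bX_h,-)$ on $p$-local modules commutes with $H\Z\wedge-$, and it lowers connectivity by at most $\delta$. Also $H\Z\wedge\bX_h\simeq H_*\bX_h$, since this homology lies in one degree. Lemma~\ref{lem:ext} now gives
\[
H_j(\bH_{w,h})\cong H_j(\HGC^{w,h}_{m,n}\otimes\Z_p)\qquad\text{for }j\leq\mu-\delta=\nu+m+1.
\]

By \eqref{eq:bounds}, the complex $\HGC^{w,h}_{m,n}$ occupies at most $2w\leq 2p-4$ consecutive degrees. Lemma~\ref{lem:moore} applies, and gives
\[
\tau_{\leq\nu+m}\bH_{w,h}\simeq\tau_{\leq\nu+m}\Sph[\HGC^{w,h}_{m,n}\otimes\Z_p].
\]
The graph complex lies in positive degrees, so the target of \eqref{eq:compare} is connected. So is the source, by Lemma~\ref{lem:tower}(2). Applying $\tau_{\leq\nu+m}$ to \eqref{eq:compare} gives the theorem.
\end{proof}

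\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:tower}(3), truncating the operads at arity $p-1$ does not change the left hand side. By \eqref{eq:bounds}, the graphs of weight $\geq p-1$ have degree at least $\nu+1$, so removing them does not change the right hand side. The result now follows from Theorem~\ref{thm:trunc}.
\end{proof}

\section{The homotopy groups and the optimality of the range}

\subsection{Proof of Corollary~\ref{cor:groups}}
Let $p>k$ be a prime, so that $p$ is odd and $i-1\leq\nu$. Let $A$ be a finitely generated $\Z_p$-module. The group $\pi_s$ of the Moore spectrum of $A$ is an extension of $\mathrm{Tor}(A,\st_{s-1})$ by $A\otimes\st_s$.

This extension splits. It is enough to check this for $A=\Z/p^a$. An element of order $p^b\leq p^a$ of $\st_{s-1}$ lifts to $\pi_s(\Sph/p^b)$, which is killed by $p^b$ because $p$ is odd. The map $\Sph/p^b\to\Sph/p^a$ of degree one on the top cell then provides a lift of the same order.

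Comparing with the universal coefficient theorem, we get
\[
\pi_{i-1}\Sph[\HGC_{m,n}\otimes\Z_p]\cong\bigoplus_sH_{i-1-s}(\HGC_{m,n}\otimes\st_s)\otimes\Z_p.
\]
By Theorem~\ref{thm:main}, the two sides of \eqref{eq:groups} become isomorphic after tensoring with $\Z_p$, for every prime $p>k$. Both are finitely generated $\Z[1/k!]$-modules, by Lemma~\ref{lem:tower} and \eqref{eq:bounds}. Hence they are isomorphic.\qed

\subsection{Proof of Proposition~\ref{prop:sharp}}
We localize all groups at $p$. We have $i=m+1$. By \eqref{eq:bounds}, every graph of degree $\leq m$ is a tree. Since $c$ is even, a tree with two hairs at one vertex has an odd automorphism. Only the graph with a single edge and no internal vertex remains, in degree $c-1$. So the right hand side of \eqref{eq:groups} is the finite group $\st_{m+1-c}$.

Let $G(c)$ be the monoid of self-equivalences of $S^{c-1}$, and let $G$ be the colimit of these monoids. We use two known isomorphisms, valid for $n-m\geq 3$ and $n\geq 5$:
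\[
\pi_j\Map^h(\lD_m,\lD_n)\cong\pi_j(\mathrm{Top}(n)/\mathrm{Top}(n,m))\cong\pi_j(G,G(c)).
\]
Here $\mathrm{Top}(n,m)$ is the group of homeomorphisms of $\R^n$ which fix $\R^m$ pointwise. The first isomorphism holds for $j>m$ \cite[Section 1]{BW}, and the second for $j\leq n-3$ \cite{La,Mi}. Both apply to $j=m+1$. So the left hand side of \eqref{eq:groups} surjects onto the kernel of $\pi_mG(c)\to\pi_mG=\st_m$.

The evaluation $G(c)\to S^{c-1}$ has a $p$-local section, since its composite with the clutching map of the tangent bundle of $S^c$ has degree $\pm2$. Hence
\[
\pi_mG(c)\cong\pi_m(S^{c-1})\oplus\pi_{pc-3}(S^{c-1}).
\]
The first summand is $\st_{m+1-c}$, by \eqref{eq:serre}. The second lies in the first stem where \eqref{eq:serre} fails. It surjects onto $\st_m$ with kernel $\Z/p$, by the double suspension sequence and the absence of elements of mod $p$ Hopf invariant one for $c\geq 4$ \cite{To,Ne}. The kernel of $\pi_mG(c)\to\st_m$ thus has order at least $p\,|\st_{m+1-c}|$. This exceeds the order of the right hand side.\qed

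\end{document}
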